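\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\BJ}{\mathbb{J}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BS}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bg}{\boldsymbol{g}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\T}{\textnormal{T}}
\newcommand{\Prob}{\textnormal{Prob}\,}
\newcommand{\ex}{\mathsf{E}\,}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

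\title{Lower Bounds for Sphere Covering: Linear Density, the Cross-Polytope, and Beyond the Simplex Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Coverings of the sphere by equal caps underlie several approximation algorithms for tensor norms. Good coverings are known, but the basic lower bounds have remained conjectural. In this paper we prove that every covering of the unit sphere of $\R^n$ by equal caps smaller than a hemisphere has density at least $n/(e\sqrt e)$. We also prove that the regular cross-polytope gives the unique optimal covering by $2n$ caps in every dimension. These results confirm two conjectures of B\"or\"oczky and Wintsche, and both follow from one inequality for the centroid of a spherical simplex. We then show that the constant $1/(e\sqrt e)$ can be raised by a universal amount once the cosine of the angular radius exceeds a large multiple of $1/\sqrt n$. This proves the conjectured simplex bound in that range. It also improves, by a constant factor in all high dimensions, the 1959 lower bound of Coxeter, Few and Rogers for covering Euclidean space by equal balls.
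\end{abstract}

\section{Introduction}\label{sec:introduction}

Many hard optimization problems over the unit sphere $\BS^n:=\{\bx\in\R^n:\|\bx\|=1\}$ can be solved approximately by replacing the sphere with finitely many of its points. Call $\{\bv_1,\bv_2,\dots,\bv_m\}\subseteq\BS^n$ a \emph{$\tau$-hitting set} if the spherical caps
\[
\BB^n(\bv_i,\tau):=\left\{\bx\in\BS^n:\bv_i^{\T}\bx\ge\tau\right\},\quad i=1,2,\dots,m,
\]
cover $\BS^n$. He, Hu, Jiang and Li~\cite{HHJL23} showed that such a set approximates both the spectral norm and the nuclear norm of a tensor of order three within the ratio $\tau$. The cost is $m$ singular value problems for the former and $m$ semidefinite constraints for the latter. They therefore constructed hitting sets with large $\tau$ and small $m$. For example, an orthonormal basis and its negation give $\tau=1/\sqrt n$ with $m=2n$. This paper asks how good a hitting set can possibly be.

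The usual measure is the \emph{density}, the total volume of the caps divided by the volume of the sphere. Coverings of density $O(n\ln n)$ exist for every radius~\cite{R63,BW03,D07}. In the other direction, Coxeter, Few and Rogers~\cite{CFR59} proved that no covering of $\R^d$ by equal balls is thinner than the covering of a regular simplex by balls at its vertices. Their bound is asymptotic to $d/(e\sqrt e)$, and to our knowledge its leading constant has not been improved since. The analogous statement on the sphere is the conjectured \emph{simplex bound}; see~\cite{B04,JM20}. B\"or\"oczky and Wintsche~\cite{BW03} conjectured the weaker statement that the density is at least a universal multiple of $n$ whenever $\tau>0$. This is known for very small caps, by comparison with the Euclidean case, and Jones and McPartlon~\cite{JM20} treated caps of normalized volume at least $2^{-o(\sqrt n)}$. Caps of a fixed angular radius belong to neither regime. Both conjectures are recalled as open in~\cite{HHJL23}.

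Exactly optimal coverings are rarely known. B\"or\"oczky and Wintsche also conjectured that the above example with $m=2n$, the regular cross-polytope, is optimal. This was proved for $n=3$ by Fejes T\'oth~\cite{F53} and for $n=4$ by Dalla, Larman, Mani-Levitska and Zong~\cite{DLMZ00}. For general $n$ it is known among centrally symmetric sets~\cite{B22}.

We prove the linear density conjecture and the cross-polytope conjecture in all dimensions, and we go beyond the simplex bound when $n\tau^2$ is large. Table~\ref{table:list} lists the results, where $\epsilon_0$ and $\gamma_0$ are positive universal constants. We do not compute these two constants, and we do not prove the exact simplex bound for every pair $(n,\tau)$.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|}
\hline
Covering & Conclusion & Reference\\
\hline
$\BS^n$, $\tau\ge1/\sqrt n$ & $m\ge2n$, with equality only for the cross-polytope & Theorem~\ref{thm:cross}\\
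$\BS^n$, any $\tau>0$ & density $\ge e^{-3/2}n$ & Theorem~\ref{thm:density}\\
$\BS^n$, $\tau\ge\sqrt{\gamma_0/n}$ & density $\ge(e^{-3/2}+\epsilon_0)n$ & Theorem~\ref{thm:beyond}\\
$\BS^n$, $\tau\ge\sqrt{\gamma_0/n}$ & the simplex bound holds strictly & Corollary~\ref{thm:simplex}\\
$\R^d$, $d\ge\gamma_0$ & density $\ge(e^{-3/2}+\epsilon_0)d$ & Corollary~\ref{thm:euclid}\\
\hline
\end{tabular}
\caption{Lower bounds for coverings by equal caps and equal balls}\label{table:list}
\end{table}

As in~\cite{CFR59}, we triangulate using the centers and study one simplex at a time. The Euclidean proof averages over permutations of the vertices. That step does not carry over, because on the sphere the distribution of barycentric coordinates depends on the shape of the simplex. Instead we use the covering condition at a single point of each simplex, its centroid, and average along the arcs that leave one vertex. This reduces the problem to the convexity of a function of one variable. Conditioning on all coordinates but one and optimizing over the remaining local laws is in the spirit of the occupancy method of Davies, Jenssen, Perkins and Roberts~\cite{DJPR17}.

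Section~\ref{sec:lower} proves the centroid inequality and the first two results of Table~\ref{table:list}. Section~\ref{sec:beyond} shows that near equality is impossible when $n\tau^2$ is large, which gives the other three. Section~\ref{sec:remark} lists the questions that remain.

\subsection*{Notation and standard facts}

We follow the notation of~\cite{HHJL23}. In particular $\BS^n$ lies in $\R^n$, and $n\ge2$ throughout. Vectors are in boldface, $\|\bullet\|$ is the Euclidean norm, and $\|\bullet\|_*$ is the matrix nuclear norm. Volumes and integrals on $\BS^n$ refer to the uniform probability measure. The volume of a cap of angular radius $\rho$ is denoted by $\delta(\rho)$ and is proportional to $\int_0^\rho\sin^{n-2}\theta\,d\theta$. The density of a $\tau$-hitting set is thus $m\,\delta(\arccos\tau)$.

Let $Q(t)$ be the probability that a standard Gaussian variable exceeds $t$. If $\bg'$ is a standard Gaussian vector in $\R^{n-1}$, then
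\begin{equation}\label{eq:cap}
\delta(\rho)=\ex Q\left(\|\bg'\|\cot\rho\right).
\end{equation}
The function $t\mapsto Q(\sqrt t)$ is convex on $[0,\infty)$. We write $\kappa$ for the expected norm of a standard Gaussian vector in $\R^n$, so that $\sqrt n/2\le\kappa\le\sqrt n$.

We use two facts on log-concavity. By Pr\'ekopa's theorem~\cite{P73}, marginals of log-concave functions are log-concave. By Borell's lemma~\cite{B74}, if $f$ is a linear function of a random vector with a log-concave density, then
\begin{equation}\label{eq:borell}
\Prob\{|f|\le s\}\ge\tfrac23\quad\Longrightarrow\quad\ex f^4=O(s^4),
\end{equation}
with a universal constant.

\section{Lower bounds for hitting sets}\label{sec:lower}

Fix a $\tau$-hitting set of $m$ distinct points with $\tau>0$. Its convex hull contains the ball of radius $\tau$ about the origin, so $m\ge n+1$. Triangulate the boundary of the hull without new vertices and project it radially onto $\BS^n$. The resulting spherical simplices are called \emph{cells}. The \emph{star} $\BA_i$ is the union of the cells having $\bv_i$ as a vertex. Almost every point lies in exactly $n$ stars.

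When working in one cell, we label its vertices $\bv_1,\bv_2,\dots,\bv_n$. Their convex combinations lie on the boundary of the hull, and therefore
\begin{equation}\label{eq:cover}
\Big\|\sum_{j=1}^ny_j\bv_j\Big\|\ge\tau\sum_{j=1}^ny_j\quad\mbox{for all }\by\ge{\bf0}.
\end{equation}

Let $\bx=\sum_jy_j\bv_j$ be a point of the cell. In polar coordinates about $\bv_j$ it reads $\bx=\cos\theta_j\,\bv_j+\sin\theta_j\,\bu$, where $\bu$ is a unit vector orthogonal to $\bv_j$. The arc from $\bv_j$ in direction $\bu$ meets the opposite facet of the cell at an angle $\rho_j=\rho_j(\bu)\in(0,\pi)$. Writing $\bx$ in terms of the two ends of this arc gives
\begin{equation}\label{eq:arc}
y_j=\frac{\sin(\rho_j-\theta_j)}{\sin\rho_j}\quad\mbox{and}\quad\bv_j^{\T}\bx=\cos\theta_j.
\end{equation}
If $\bx$ is uniform in the cell, then given $\bu$ the angle $\theta_j$ has density proportional to $\sin^{n-2}\theta$ on $[0,\rho_j]$. Almost every direction at a vertex belongs to exactly one cell. Hence, up to a null set, the star of $\bv_j$ is $\{\theta_j\le\rho_j(\bu)\}$.

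\subsection{Two averages over a spherical cap}

For $\rho\in(0,\pi)$, let $\theta$ have density proportional to $\sin^{n-2}\theta$ on $[0,\rho]$. In view of~\eqref{eq:arc} we define
\[
a(\rho):=\ex\frac{\sin(\rho-\theta)}{\sin\rho}\quad\mbox{and}\quad
b(\rho):=\ex\cos\theta=\frac{\sin^{n-1}\rho}{(n-1)\int_0^\rho\sin^{n-2}\theta\,d\theta}.
\]
The function $b$ is positive and strictly decreasing, with limit $1$ at zero. Also $a(\frac\pi2)=b(\frac\pi2)$. The first lemma says that the curve $(b,a)$ lies above its tangent lines.

\begin{lemma}\label{thm:tangent}
The function $a$ is strictly increasing, with limit $\frac1n$ at zero. For every $\rho\in(0,\pi)$ there is a number $\lambda(\rho)>0$ such that
\begin{equation}\label{eq:tangent}
a(\varphi)-a(\rho)\ge-\lambda(\rho)\left(b(\varphi)-b(\rho)\right)\quad\mbox{for all }\varphi\in(0,\pi),
\end{equation}
and one can take $\lambda(\frac\pi2)=\frac\pi2-1$.
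\end{lemma}
\begin{proof}
Define $h(\cos\rho):=\sin^{-n}\rho\int_0^\rho\sin^{n-1}\theta\,d\theta$. Then
\[
\frac{d}{d\rho}\int_0^\rho(\cos\theta-\cot\rho\sin\theta)\sin^{n-2}\theta\,d\theta=h(\cos\rho)\sin^{n-2}\rho,
\]
so $a(\rho)=\ex h(\cos\theta)$. The substitution $\cos\theta=1-(1-c)w$ gives
\[
h(c)=\int_0^1\frac{w^{n/2-1}}{1+c}\left(w+\frac{2(1-w)}{1+c}\right)^{n/2-1}dw.
\]
The function $\frac1{1+c}$ is strictly decreasing and strictly log-convex. Sums, products and nonnegative powers preserve log-convexity. Hence the integrand, and with it $h$, is strictly decreasing and strictly convex on $(-1,1]$. As $h(1)=\frac1n$, the first claim follows.

Fix $\rho$, let $c_0=\cos\rho$, and put
\[
\lambda(\rho):=\frac{h(c_0)-a(\rho)}{b(\rho)-c_0}>0,\qquad
\psi(c):=h(c)-a(\rho)+\lambda(\rho)(c-b(\rho)).
\]
The function $\psi$ is strictly convex, vanishes at $c_0$, and has weighted mean zero over $[c_0,1]$. It therefore has a second zero $c_1\in(c_0,1)$, is negative on $(c_0,c_1)$, and is positive outside $[c_0,c_1]$. Thus $\int_0^\varphi\psi(\cos\theta)\sin^{n-2}\theta\,d\theta$ first increases from zero, then decreases to zero at $\varphi=\rho$, and then increases again. It is never negative, which is~\eqref{eq:tangent}. Finally, Wallis' identity gives
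\[
1+\lambda(\tfrac\pi2)=\frac{h(0)}{b(\frac\pi2)}=(n-1)\int_0^{\pi/2}\sin^{n-1}\theta\,d\theta\int_0^{\pi/2}\sin^{n-2}\theta\,d\theta=\frac\pi2.\qedhere
\]
\end{proof}

By monotonicity, every $\tau\in[\frac1{\sqrt n},1)$ determines a unique angle $\rho_\tau\in(0,\frac\pi2]$ with
\begin{equation}\label{eq:rho}
b(\rho_\tau)=n\tau^2a(\rho_\tau).
\end{equation}
We shall see that an average star is no larger than a cap of radius $\rho_\tau$. The next lemma compares this cap with the covering caps.

\begin{lemma}\label{thm:ratio}
If $\frac1{\sqrt n}\le\tau<1$, then $\delta(\arccos\tau)\ge e^{-3/2}\delta(\rho_\tau)$.
\end{lemma}
\begin{proof}
Write $\rho=\rho_\tau$ and define $\theta(s)$ for $s\ge0$ by $\delta(\theta(s))=e^{-s}\delta(\rho)$. Since $\delta$ is increasing and log-concave, $\theta(s)$ is decreasing and convex. As $\rho\le\frac\pi2$, both
\[
x(s):=\cos\theta(s)\quad\mbox{and}\quad y(s):=\frac{\sin(\rho-\theta(s))}{\sin\rho}
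\]
are increasing and concave, and $y(0)=0$.

Let $s$ be exponential with mean one. Then $a(\rho)=\ex y(s)$, and by Jensen's inequality
\begin{equation}\label{eq:b}
b(\rho)=\ex x(s)\le x(1).
\end{equation}
Integrating $(\cos\theta\sin^{n-1}\theta)'=(n\cos^2\theta-1)\sin^{n-2}\theta$ over $[0,\rho]$ shows that $\ex[x(s)y(s)]=\frac1n$. Hence $\frac1{na(\rho)}$ is the mean of $x(s)$ under the density proportional to $y(s)e^{-s}$. Because $y(s)/s$ is nonincreasing, this density has mean at most $2$, the mean of the density $se^{-s}$. Jensen's inequality gives $\frac1{na(\rho)}\le x(2)$. By~\eqref{eq:rho},
\[
\tau\le\sqrt{x(1)x(2)}\le\frac{x(1)+x(2)}2\le x(\tfrac32),
\]
that is, $\arccos\tau\ge\theta(\frac32)$.
\end{proof}

\subsection{The centroid of a cell}

Let $\bx=\sum_jy_j\bv_j$ be uniform in a cell, and set
\[
a_j:=\ex y_j\quad\mbox{and}\quad b_j:=\ex\bv_j^{\T}\bx.
\]
By~\eqref{eq:arc}, the pair $(a_j,b_j)$ is an average of pairs $(a(\varphi),b(\varphi))$. Lemma~\ref{thm:tangent} therefore bounds $a_j$ from below. We also need a bound from above.

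\begin{lemma}\label{thm:product}
For every vertex of a cell and every $\rho\in(0,\frac\pi2]$, one has $a_jb_j\le\kappa^{-2}\le2a(\rho)b(\rho)$.
\end{lemma}
\begin{proof}
Let $\BK$ be a convex cone with nonempty interior, let $\bv\in\BK$ be a unit vector, and let $\bg$ be standard Gaussian. Consider
\[
S(s):=\frac{\Prob\{\bg\in\BK+s\bv\}}{\Prob\{\bg\in\BK\}}=\ex\left[e^{-s\bv^{\T}\bg-s^2/2}\,\middle|\,\bg\in\BK\right].
\]
This function is log-concave by Pr\'ekopa's theorem, and $S(0)=1$.

First let $\BK$ be the cone over the cell and $\bv=\bv_j$. For $s\ge0$, $S$ is the tail function of the $j$th coefficient of $\bg$ given $\bg\in\BK$. The norm and the direction of $\bg$ are independent, so $\int_0^\infty S=\kappa a_j$ and $S'(0)=-\kappa b_j$. Log-concavity gives $S(s)\le e^{-\kappa b_js}$. Integrating proves the first inequality, which is trivial if $b_j\le0$.

Next let $\BK$ be the cone over $\BB^n(\bv,\cos\rho)$. In the same way $\int_0^\infty S=\kappa a(\rho)$ and $S'(0)=-\kappa b(\rho)$. Now $S(s)$ is proportional to $\ex Q(s+\|\bg'\|\cot\rho)$, which is convex for $s\ge0$. Hence $S(s)\ge\max\{1-\kappa b(\rho)s,0\}$, and integrating proves the second inequality.
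\end{proof}

The following inequality is the key step. It says that the centroid of a cell is, on average, close to the vertices.

\begin{proposition}\label{thm:centroid}
Let $\rho\in(0,\frac\pi2]$ and write $a=a(\rho)$, $b=b(\rho)$, $\lambda=\lambda(\rho)$. Every cell of a $\tau$-hitting set with $\tau>0$ satisfies
\[
\sum_{j=1}^nb_j\ge nb+\frac{nab-b^2\tau^{-2}}{a+\lambda b}.
\]
\end{proposition}
\begin{proof}
We claim that for every $j$,
\begin{equation}\label{eq:local}
(a_j-a)(b_j-2b)\le\lambda b(b_j-b).
\end{equation}
Averaging~\eqref{eq:tangent} gives $a_j-a\ge-\lambda(b_j-b)$. If $b_j\le2b$, the left side of~\eqref{eq:local} is thus at most
\[
\lambda(b_j-b)(2b-b_j)=\lambda b(b_j-b)-\lambda(b_j-b)^2.
\]
If $b_j>2b$, then $a_j\le a$ by Lemma~\ref{thm:product}. The left side is then nonpositive and the right side is positive. This proves the claim.

Adding $a(b_j-b)$ to both sides of~\eqref{eq:local} and summing over $j$ yields
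\[
\sum_ja_jb_j-2b\sum_ja_j+nab\le(a+\lambda b)\sum_j(b_j-b).
\]
The centroid is $\ex\bx=\sum_ja_j\bv_j$, so $\sum_ja_jb_j=\|\ex\bx\|^2$. By~\eqref{eq:cover} this is at least $\tau^2s^2$, where $s=\sum_ja_j$. It remains to note that $\tau^2s^2-2bs\ge-b^2\tau^{-2}$.
\end{proof}

\subsection{Cardinality and density}

We now sum over the cells and compare each star with a cap. The symbol $\triangle$ denotes symmetric difference.

\begin{proposition}\label{thm:main}
In the setting of Proposition~\ref{thm:centroid}, let $\BB_i:=\BB^n(\bv_i,\cos\rho)$. Then
\begin{equation}\label{eq:main}
\left(m\delta(\rho)-n\right)(b-\cos\rho)\ge\frac{nab-b^2\tau^{-2}}{a+\lambda b}+\sum_{i=1}^m\int_{\BA_i\triangle\BB_i}\left|\bv_i^{\T}\bx-\cos\rho\right|d\bx.
\end{equation}
In particular, $m\ge n/\delta(\rho_\tau)$ whenever $\tau\ge\frac1{\sqrt n}$.
\end{proposition}
\begin{proof}
The function $f_i(\bx)=\bv_i^{\T}\bx-\cos\rho$ is nonnegative exactly on $\BB_i$. Hence
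\[
\delta(\rho)(b-\cos\rho)=\int_{\BB_i}f_i=\int_{\BA_i}f_i+\int_{\BA_i\triangle\BB_i}|f_i|.
\]
The sum $\sum_i\int_{\BA_i}f_i$ is the average of $\sum_jb_j-n\cos\rho$ over the cells, weighted by volume. Proposition~\ref{thm:centroid} now gives~\eqref{eq:main}. For $\rho=\rho_\tau$ the fraction in~\eqref{eq:main} vanishes.
\end{proof}

This bound is close to the truth even in low dimensions. For $n=3$ and $m=12$ it gives $\tau<0.7952$, while the icosahedron has $\tau>0.7946$. At $\rho=\frac\pi2$ it is exact.

\begin{theorem}\label{thm:cross}
Every $\tau$-hitting set of $\BS^n$ with $\tau>0$ has cardinality
\begin{equation}\label{eq:linear}
m\ge2n+\frac4\pi\left(n-\frac1{\tau^2}\right).
\end{equation}
Consequently, $m\le2n$ implies $\tau\le\frac1{\sqrt n}$, with equality only if the set consists of an orthonormal basis and its negation.
\end{theorem}
\begin{proof}
Take $\rho=\frac\pi2$ in~\eqref{eq:main}. Here $\delta(\rho)=\frac12$, $a=b$ and $a+\lambda b=\frac\pi2b$, which gives~\eqref{eq:linear}.

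Suppose $m\le2n$ and $\tau=\frac1{\sqrt n}$. Then $m=2n$ and all the integrals in~\eqref{eq:main} vanish. Thus $\rho_i(\bu)=\frac\pi2$ for every $i$ and almost every $\bu$. Every vertex of a cell is therefore orthogonal to the opposite facet, so the vertices of every cell form an orthonormal basis. Fix one cell with vertices $\bv_1,\dots,\bv_n$. Its neighbor across the facet opposite $\bv_j$ must have $-\bv_j$ as the remaining vertex. This accounts for all $2n$ points.
\end{proof}

\begin{theorem}\label{thm:density}
For every $n\ge2$ and $\tau>0$, every $\tau$-hitting set of $\BS^n$ has density
\[
m\,\delta(\arccos\tau)\ge\frac n{e\sqrt e}.
\]
\end{theorem}
\begin{proof}
For $\tau\ge\frac1{\sqrt n}$, combine Proposition~\ref{thm:main} with Lemma~\ref{thm:ratio}. Now let $t=\tau\sqrt n<1$. By~\eqref{eq:cap} and Jensen's inequality,
\[
\delta(\arccos\tau)\ge Q\left(t\sqrt{\frac{n-1}{n-t^2}}\right)\ge Q(t).
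\]
If $t\le0.76$, we are done because $m>n$ and $Q(0.76)>0.2236>e^{-3/2}$. If $0.76\le t<1$, then by~\eqref{eq:linear} the density is at least $nf(t)Q(t)$, where $f(t)=2+\frac4\pi(1-t^{-2})$. The product $fQ$ is log-concave on $[0.76,1]$, so its minimum is at an endpoint. Both endpoint values exceed $e^{-3/2}$, since $f(0.76)>1$ and $2Q(1)>0.31$.
\end{proof}

These results limit what hitting sets can do for tensor norms. The algorithm of~\cite{HHJL23} for the spectral norm of an order-three tensor maximizes the trilinear form with its first argument restricted to the hitting set. On a unit rank-one tensor with first factor $\bx$, it returns $\max_i|\bv_i^{\T}\bx|$. If it solves $k$ singular value problems, its worst-case ratio is thus at most the best $\tau$ for the $2k$ points $\pm\bv_i$. Theorem~\ref{thm:density} and the estimate $\delta(\arccos\tau)\le e^{-n\tau^2/2}$ from~\cite{B97} bound this ratio as follows. The order of magnitude in this corollary is classical~\cite{BF88}.

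\begin{corollary}
Every $\tau$-hitting set of $\BS^n$ with $\tau>0$ and cardinality $m$ satisfies $n\tau^2\le2\ln\frac mn+3$.
\end{corollary}

\section{Beyond the simplex bound}\label{sec:beyond}

The constant in Theorem~\ref{thm:density} is the one attained asymptotically by a single regular simplex. In this section we show that a whole covering cannot attain it when $n\tau^2$ is large.

\begin{theorem}\label{thm:beyond}
There are universal constants $\epsilon_0,\gamma_0>0$ such that every $\tau$-hitting set of $\BS^n$ with $\tau\ge\sqrt{\gamma_0/n}$ has density at least $(e^{-3/2}+\epsilon_0)n$.
\end{theorem}

We first show that in a nearly extremal covering, the directions from a typical point to the nearby centers are nearly orthonormal. We then show that this property cannot survive a small random move of the point. To measure it, define for a positive semidefinite matrix $A$
\[
\Delta(A):=\max_{O\preceq Y\preceq I}\tr\left(Y(A-I)\right),
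\]
the total amount by which the eigenvalues of $A$ exceed one. The function $\Delta$ is convex, monotone, and $1$-Lipschitz in the nuclear norm. It does not increase under compression to a subspace. It takes the same value at $\sum_i\bw_i\bw_i^{\T}$ and at the Gram matrix of the $\bw_i$.

\subsection{The structure of nearly extremal coverings}\label{sec:structure}

Suppose that Theorem~\ref{thm:beyond} fails. Then there is a sequence of hitting sets with $\tau\sqrt n\to\infty$ and density at most $(e^{-3/2}+o(1))n$. All limits in this subsection are taken along this sequence. Put $\rho=\rho_\tau$ and $\BB_i=\BB^n(\bv_i,\cos\rho)$. Lemma~\ref{thm:ratio} and Proposition~\ref{thm:main} give
\begin{equation}\label{eq:tight}
m\delta(\rho)=(1+o(1))n.
\end{equation}
Moreover $\delta(\rho)\le e^{3/2}\delta(\arccos\tau)\to0$, so $\sqrt n\cos\rho\to\infty$. The natural units for angles and for coefficients are, respectively,
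\[
\ell:=\frac{\tan\rho}n\quad\mbox{and}\quad\alpha:=\frac\ell{\sin\rho}.
\]
Note that $n\ell^2\to0$ and $\rho/\ell\to\infty$. Uniformly for bounded $s$,
\begin{equation}\label{eq:scale}
\frac{\sin(\rho+s\ell)}{\sin\rho}=1+\frac{s+o(1)}n\quad\mbox{and}\quad\frac{\delta(\rho+s\ell)}{\delta(\rho)}\to e^s.
\end{equation}
The second statement follows from the first by dominated convergence, as the ratio of sines is at most $e^{s/n}$ by concavity.

\begin{lemma}\label{thm:stars}
The stars are close to caps, in the sense that $\sum_{i=1}^m\vol(\BA_i\triangle\BB_i)=o(n)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:b} and~\eqref{eq:scale}, $b(\rho)-\cos\rho=O(\ell\sin\rho)$. By~\eqref{eq:tight}, the sum of the integrals in~\eqref{eq:main} is therefore $o(n\ell\sin\rho)$. Fix $\eta>0$ and consider the shell of points whose angle to $\bv_i$ is within $\eta\ell$ of $\rho$. Outside it, the $i$th integrand is at least $(\eta-o(1))\ell\sin\rho$. The volumes of the $m$ shells add up to $(e^\eta-e^{-\eta}+o(1))n$. Hence $\sum_i\vol(\BA_i\triangle\BB_i)\le(e^\eta-e^{-\eta}+o(1))n$, and $\eta$ is arbitrary.
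\end{proof}

For $\bx\in\BS^n$, define
\[
\bw_i(\bx):=\frac{\bv_i-(\bv_i^{\T}\bx)\bx}{\sin\rho}\quad\mbox{and}\quad
A(\bx):=\sum_{i:\,\bx\in\BB_i}\bw_i(\bx)\bw_i(\bx)^{\T}.
\]
Every vector appearing in this sum has norm at most one.

\begin{proposition}\label{thm:ortho}
If $\bx$ is uniform on $\BS^n$, then $\ex\Delta(A(\bx))=o(n)$.
\end{proposition}
\begin{proof}
We first find an approximate linear relation in a typical cell. Choose $\bx$ uniformly, and then choose a vertex $\bv_j$ of its cell uniformly. By Lemma~\ref{thm:stars} and~\eqref{eq:tight}, the law of $(j,\bx)$ is within $o(1)$ in total variation of a second law, in which $j$ is uniform among all $m$ indices and $\bx$ is uniform in $\BB_j$. Under the second law, $s_j:=(\rho-\theta_j)/\ell$ converges in distribution to a standard exponential variable, and
\[
\ex\left|\frac{\delta(\rho_j)}{\delta(\rho)}-1\right|=\frac1{m\delta(\rho)}\sum_i\vol(\BA_i\triangle\BB_i)\to0.
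\]
Thus $(\rho_j-\rho)/\ell\to0$ in probability. Returning to the first law and using~\eqref{eq:arc} and~\eqref{eq:scale}, we obtain
\begin{equation}\label{eq:limits}
\frac{y_j}\alpha-s_j\to0\quad\mbox{and}\quad\frac{\bv_j^{\T}\bx-\cos\rho}{\alpha\sin^2\rho}-s_j\to0\quad\mbox{in probability}.
\end{equation}
Let $G$ be the Gram matrix of the vertices of the cell, and let $M:=G/\sin^2\rho-I$. Since $\bv_j^{\T}\bx=(G\by)_j$, there is a positive sequence $\epsilon\to0$ such that, with probability $1-o(1)$,
\begin{equation}\label{eq:relation}
\left|(M\by)_j-\frac{\cos\rho}{\sin^2\rho}\right|\le\epsilon\alpha.
\end{equation}

Call a vertex $\bv_j$ of a cell \emph{good} if
\begin{enumerate}
\item[(i)] inequality~\eqref{eq:relation} holds on at least nine tenths of the cell;
\item[(ii)] $a_j\ge\sqrt\epsilon\,\alpha$;
\item[(iii)] $\kappa a_j\le1$.
\end{enumerate}
Our random vertex is good with probability $1-o(1)$. For (i) this is Markov's inequality. Condition (ii) fails with probability at most $2\,\Prob\{y_j\le2\sqrt\epsilon\,\alpha\}$, which tends to zero by~\eqref{eq:limits}. For (iii), inequality~\eqref{eq:cover} gives $\sum_j\kappa a_j\le\sqrt n/\tau=o(n)$ in every cell.

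Next we turn~\eqref{eq:relation} into a statement about $M$. Fix a cell whose set $\BJ$ of good vertices is nonempty, and fix $k\in\BJ$. Let $\bz$ be the coefficient vector of a standard Gaussian vector conditioned on the cone over the cell. Its density is proportional to $e^{-\bz^{\T}G\bz/2}$ on the nonnegative orthant, and $\ex z_i=\kappa a_i$. For $i,j\in\BJ$, put
\[
f_j:=(M\bz)_j-(M\bz)_k\quad\mbox{and}\quad\zeta_i:=z_i(G\bz)_i-1.
\]
By (i), $|f_j|\le4\epsilon\alpha\sqrt n$ with probability at least $\frac45-o(1)$. Hence $\ex f_j^2=O(\epsilon^2\alpha^2n)$ by~\eqref{eq:borell}.

Integration by parts gives $\ex[f\zeta_i]=\ex[z_i\,\partial f/\partial z_i]$ for every polynomial $f$, as the factor $z_i$ removes the boundary term. In particular,
\[
\ex[f_j\zeta_i]=(M_{ji}-M_{ki})\kappa a_i\quad\mbox{and}\quad\ex\zeta_i^2=1+\ex z_i^2=O(1),
\]
where the last step uses (iii) and~\eqref{eq:borell}. By the triangle and Cauchy--Schwarz inequalities,
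\[
\left\|\left(\ex[f_j\zeta_i]\right)_{j,i\in\BJ}\right\|_*\le\Big(\sum_{j\in\BJ}\ex f_j^2\Big)^{1/2}\Big(\sum_{i\in\BJ}\ex\zeta_i^2\Big)^{1/2}=O(\epsilon\alpha n^{3/2}).
\]
Dividing column $i$ by $\kappa a_i$ and using (ii), we obtain, uniformly over the cells,
\begin{equation}\label{eq:nuclear}
\left\|(M_{ji}-M_{ki})_{j,i\in\BJ}\right\|_*=O(\sqrt\epsilon\,n).
\end{equation}

Finally, let $\bx$ lie in this cell. Let $W$ be the Gram matrix of the vectors $\bw_j(\bx)$ with $j\in\BJ$ and $\bx\in\BB_j$. Its entries satisfy
\[
(W-I)_{ji}=M_{ji}-\frac{(\bv_j^{\T}\bx)(\bv_i^{\T}\bx)}{\sin^2\rho}.
\]
By~\eqref{eq:nuclear}, $W-I$ is a matrix of rank at most two plus a matrix of nuclear norm $O(\sqrt\epsilon\,n)$. Its eigenvalues are at least $-1$, so the negative ones have total magnitude at most $2+O(\sqrt\epsilon\,n)$. Its trace is nonpositive, so the same bound holds for the positive ones. That is, $\Delta(W)=o(n)$.

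Each remaining term of $A(\bx)$ increases $\Delta$ by at most one. Such a term comes either from a vertex that is not good or from an index with $\bx\in\BB_i\setminus\BA_i$. The expected number of terms of either kind is $o(n)$.
\end{proof}

\subsection{A random move destroys orthonormality}

The contradiction will come from the following fact, which is independent of coverings.

\begin{lemma}\label{thm:gauss}
There is a universal constant $c>0$ with the following property. If $n$ is large enough, $\bu_1,\dots,\bu_{4n}\in\BS^n$, and $\bg$ is standard Gaussian in $\R^n$, then the matrix
\[
B:=\sum_{i:\,\bu_i^{\T}\bg\ge4}\bu_i\bu_i^{\T}
\]
satisfies $\ex\Delta(B)\ge cn$.
\end{lemma}
\begin{proof}
Suppose that $\ex\Delta(B)=o(n)$ along a sequence with $n\to\infty$. Let $p=Q(4)$ and $S=\sum_{i=1}^{4n}\bu_i\bu_i^{\T}$. By convexity, $\Delta(pS)\le\ex\Delta(B)=o(n)$. Let $P$ project onto the eigenspaces of $S$ with eigenvalues at most $2/p$, and put $h_{ij}=\bu_i^{\T}P\bu_j$. Then
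\begin{equation}\label{eq:loss}
\sum_i(1-h_{ii})=\tr(S(I-P))\le\frac2p\Delta(pS)=o(n).
\end{equation}
The eigenvalues of $PBP$ are at most $2/p$, and so $\tr((PBP)^2)-\tr(PBP)\le\frac2p\Delta(B)$. Taking expectations and using~\eqref{eq:loss} for the diagonal terms gives
\begin{equation}\label{eq:pairs}
\sum_{i\ne j}h_{ij}^2\,\Prob\left\{\bu_i^{\T}\bg\ge4,\ \bu_j^{\T}\bg\ge4\right\}=o(n).
\end{equation}

Discard the $o(n)$ indices with $h_{ii}<0.9$. For the remaining ones, $|h_{ij}-\bu_i^{\T}\bu_j|\le0.1$. If $h_{ij}\ge-0.8$, then $\bu_i^{\T}\bu_j\ge-0.9$, and the probability in~\eqref{eq:pairs} is at least a positive universal constant. The off-diagonal pairs with $h_{ij}\ge-0.8$ therefore contribute $o(n)$ to $\sigma:=\sum_{i,j}h_{ij}^2$.

Now $\sum_{i,j}h_{ij}^3\ge0$, because it is the squared Frobenius norm of the tensor $\sum_i(P\bu_i)^{\otimes3}$. Splitting into diagonal terms, pairs with $h_{ij}<-0.8$, and the rest, we get
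\[
\sigma\le\sum_{i,j}h_{ij}^2(1+h_{ij})\le8n+0.2\,\sigma+o(n).
\]
Thus $\sigma\le10n+o(n)$. However, the symmetric matrix $(h_{ij})$ has rank at most $n$ and trace $4n-o(n)$, so $\sigma\ge16n-o(n)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:beyond}]
Continue with the sequence of Section~\ref{sec:structure}. Let $\bx$ be uniform on $\BS^n$, let $\bg$ be standard Gaussian in $\bx^\perp$, and put
\[
\bx':=\frac{\bx+\ell\bg}{\|\bx+\ell\bg\|}.
\]
By rotation invariance, $\bx'$ is also uniform. Let $\BP(\bx)$ be the set of indices $i$ for which the angle between $\bv_i$ and $\bx$ lies in $[\rho,\rho+2\ell]$. By~\eqref{eq:tight} and~\eqref{eq:scale},
\begin{equation}\label{eq:population}
\ex|\BP(\bx)|=(e^2-1+o(1))n.
\end{equation}

For $i\in\BP(\bx)$, let $\bu_i=\bw_i(\bx)/\|\bw_i(\bx)\|$. Suppose that $\|\bg\|^2\le2n$, an event of probability $1-o(1)$. Then $\|\bx'-\bx\|\le\ell\sqrt{2n}=o(\sin\rho)$, so uniformly in $i\in\BP(\bx)$,
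\begin{equation}\label{eq:close}
\|\bw_i(\bx')-\bu_i\|=o(1).
\end{equation}
If also $\bu_i^{\T}\bg\ge4$, then far enough along the sequence
\begin{equation}\label{eq:enter}
\bv_i^{\T}(\bx+\ell\bg)\ge\cos\rho+(2-o(1))\ell\sin\rho\ge(1+n\ell^2)\cos\rho\ge\|\bx+\ell\bg\|\cos\rho,
\end{equation}
where we used $n\ell^2\cos\rho=\ell\sin\rho$. This means that $\bx'\in\BB_i$.

Let $N$ be the number of caps $\BB_i$ that contain $\bx'$. By~\eqref{eq:enter},
\[
(Q(4)-o(1))|\BP(\bx)|\le\ex[N\mid\bx].
\]
By Lemma~\ref{thm:stars}, $\ex|N-n|=o(n)$. Hence the variables $|\BP(\bx)|/n$ are uniformly integrable. As $e^2-1>4$, it follows from~\eqref{eq:population} that $|\BP(\bx)|\ge4n$ with probability bounded away from zero. By Proposition~\ref{thm:ortho}, we can then fix a point $\bx$ with
\[
|\BP(\bx)|\ge4n\quad\mbox{and}\quad\ex[\Delta(A(\bx'))\mid\bx]=o(n).
\]

Choose $4n$ indices from $\BP(\bx)$ and form the matrix $B$ of Lemma~\ref{thm:gauss}. Its law is the same as for a Gaussian vector in $\R^n$, since every $\bu_i$ lies in $\bx^\perp$. When $\|\bg\|^2\le2n$, we have $\Delta(B)\le\Delta(A(\bx'))+o(n)$ by~\eqref{eq:close} and~\eqref{eq:enter}. In all cases $\Delta(B)\le4n$. Therefore $\ex\Delta(B)=o(n)$, which contradicts Lemma~\ref{thm:gauss}.
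\end{proof}

\subsection{The simplex bound and Euclidean coverings}

Consider a regular spherical simplex in $\BS^n$ with circumradius $\arccos\tau$. Let $\omega$ be its volume and let $\phi$ be the fraction of directions at a vertex that point into it. The simplex bound is the assertion that every $\tau$-hitting set has density at least
\[
\vartheta(n,\tau):=\frac{n\phi\,\delta(\arccos\tau)}\omega.
\]
Theorem~\ref{thm:cross} proves it for $\tau=\frac1{\sqrt n}$. To compare it with Theorem~\ref{thm:beyond}, we need an estimate that is uniform in the radius.

\begin{lemma}\label{thm:regular}
If $\tau\sqrt n\to\infty$, then $\vartheta(n,\tau)\le(e^{-3/2}+o(1))n$.
\end{lemma}
\begin{proof}
Distinct vertices have a common inner product $c$ with $1-\tau^2=(1-c)(1-\frac1n)$. Thus $nc\to\infty$. Choose a uniform direction into the simplex at the vertex $\bv_n$, and let $\varphi$ be the length of the arc to the opposite facet. Then $\omega=\phi\,\ex\delta(\varphi)$.

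The vectors $\bv_i-c\bv_n$ for $i<n$ have Gram matrix $(1-c)(I+c{\bf1}{\bf1}^{\T})$. The direction can therefore be generated as that of $\sum_{i<n}z_i(\bv_i-c\bv_n)$, where $\bz\ge{\bf0}$ has density proportional to $e^{-(\|\bz\|^2+cs^2)/2}$ and $s=\sum_iz_i$. The arc ends in the direction of $\sum_{i<n}z_i\bv_i$. Hence $\varphi<\frac\pi2$ and
\begin{equation}\label{eq:cot}
(1-c)\left(\|\bz\|^2+cs^2\right)\cot^2\varphi=c^2s^2.
\end{equation}
The variable $\|\bz\|^2+cs^2$ has mean $n-1$ and is independent of $\varphi$. In particular, $(\ex z_1)^2\le\frac1{c(n-1)}\to0$.

Given $w=z_1+z_2$ and the other coordinates, $z_1-z_2$ has density proportional to $e^{-t^2/4}$ on $[-w,w]$. Its conditional second moment is thus at least $\frac{w^2}3-\frac{w^4}{12}$. By~\eqref{eq:borell}, $\ex w^4=O((\ex w)^4)=o(\ex w^2)$. It follows that
\[
\ex(z_1-z_2)^2\ge\left(\tfrac13-o(1)\right)\ex(z_1+z_2)^2,
\]
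that is, $\ex[z_1z_2]\le(\frac12+o(1))\ex z_1^2$. By symmetry, $\ex\|\bz\|^2\ge\frac{2-o(1)}n\ex s^2$.

Define $\bar\varphi\in(0,\frac\pi2)$ by $\cot^2\bar\varphi=\ex\cot^2\varphi$. Taking expectations in~\eqref{eq:cot} and using $nc\to\infty$ gives
\[
(1-c)\cot^2\bar\varphi\le\frac{c^2}{c+(2-o(1))/n}=c-\frac{2-o(1)}n,
\quad\mbox{and so}\quad\frac{1-\tau^2}{\sin^2\bar\varphi}\le1-\frac{3-o(1)}n.
\]
By~\eqref{eq:cap}, $\delta(\varphi)$ is a convex function of $\cot^2\varphi$, so $\ex\delta(\varphi)\ge\delta(\bar\varphi)$. Also $\delta(\varphi)/\sin^{n-1}\varphi$ is increasing, being proportional to $1/b(\varphi)$. We conclude that
\[
\frac{\vartheta(n,\tau)}n\le\frac{\delta(\arccos\tau)}{\delta(\bar\varphi)}\le\left(1-\frac{3-o(1)}n\right)^{(n-1)/2}=e^{-3/2}+o(1).\qedhere
\]
\end{proof}

After enlarging $\gamma_0$ if necessary, Theorem~\ref{thm:beyond} and Lemma~\ref{thm:regular} give the following.

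\begin{corollary}\label{thm:simplex}
If $\tau\ge\sqrt{\gamma_0/n}$, then every $\tau$-hitting set of $\BS^n$ has density at least $\vartheta(n,\tau)+\frac{\epsilon_0}2n$. In particular, for every fixed angular radius below $\frac\pi2$, the simplex bound holds in all sufficiently high dimensions.
\end{corollary}

Theorem~\ref{thm:beyond} allows arbitrarily small caps, so it also applies to flat space.

\begin{corollary}\label{thm:euclid}
If $d\ge\gamma_0$, then every covering of $\R^d$ by equal balls has density at least $(e^{-3/2}+\epsilon_0)d$.
\end{corollary}
\begin{proof}
Let $\vartheta_d$ be the least density of such a covering. As $r\to0$, any fixed cube in $\R^d$ can be covered by balls of radius $r$ whose total volume is $\vartheta_d+o(1)$ times that of the cube. By projecting the centers, we may assume that they lie in the cube.

Let $n=d+1$ and $\eta>0$. Using small coordinate charts, cover $\BS^n$ by finitely many images of cubes under maps that are $1$-Lipschitz for the geodesic distance. The cubes can be chosen with total volume at most $1+\eta$ times the surface area of the sphere. The images of the centers then form a $(\cos r)$-hitting set of density at most $(1+\eta)\vartheta_d+o(1)$. For small $r$ we have $n\cos^2r\ge\gamma_0$. Apply Theorem~\ref{thm:beyond}, and let first $r$ and then $\eta$ tend to zero.
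\end{proof}

\section{Concluding remarks}\label{sec:remark}

We proved that every covering of $\BS^n$ by equal caps smaller than a hemisphere has density at least $n/(e\sqrt e)$. Together with the upper bound in~\cite{BW03}, this determines the least cardinality of a $\tau$-hitting set up to a factor $O(\ln n)$ for every $\tau>0$. At $\tau=1/\sqrt n$ the least cardinality is exactly $2n$, and the optimal set is unique up to rotation.

Three questions remain. First, the exact simplex bound is still open in general when $n\tau^2<\gamma_0$, which includes all low dimensions. Second, our proof of Theorem~\ref{thm:beyond} is by contradiction and gives no useful value of $\epsilon_0$, so a quantitative version would be welcome. Third, the gap between $n$ and $n\ln n$ remains. By Lemma~\ref{thm:regular}, no bound that holds for each simplex separately can improve the order $n$. Closing the gap from below would have to use the way in which different cells fit together, as Section~\ref{sec:beyond} begins to do.

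\end{document}
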